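\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bH}{\mathbb H}
\newcommand{\bC}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}

\begin{document}

\title[Derivatives and quiver Grassmannians]{Bernstein-Zelevinsky derivatives and the cohomology of quiver Grassmannians}
\author{Claude}
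\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be an irreducible smooth representation of a $p$-adic general linear group. We prove that the endomorphism algebra of every Bernstein-Zelevinsky derivative of $\pi$ is the cohomology ring of an explicit quiver Grassmannian, and that all endomorphisms come from the Bernstein center. This gives the decomposition of every derivative into indecomposable summands and decides when it is semisimple. The simple quotients of the derivative correspond to the irreducible components of the Grassmannian.
\end{abstract}
\maketitle

\section{Introduction}

The derivatives of \cite{BZ} describe the restriction of a representation of a $p$-adic general linear group to the mirabolic subgroup. The highest derivative of an irreducible representation is irreducible \cite{Ze}, but the lower ones are usually not even semisimple. Chan and Savin \cite{CS} expressed derivatives through sign projectors in Hecke algebras. They used this to compute the derivatives of generalized Speh representations, which are semisimple (see also \cite{LM}). For a general irreducible representation, the composition factors of the derivatives can be computed from Kazhdan-Lusztig polynomials, and the simple quotients were classified by Chan \cite{C1,C2}. Neither result says how the factors are glued together. In this paper we use the Hecke algebra approach to find the endomorphism algebra and the indecomposable summands of every derivative of every irreducible representation.

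\subsection{Main results}
Let $F$ be a $p$-adic field, $\delta$ a supercuspidal representation of $GL_r(F)$, and $G_n=GL_{nr}(F)$. Let $\nu=|\det|_F$. We consider representations whose cuspidal support consists of twists $\nu^c\delta$, $c\in\mathbb Z$. The general case is a product of such cases (Remark \ref{R:lines}).

Let $\pi=Z(\fm)$ be the irreducible representation of $G_n$ with Zelevinsky multisegment $\fm=[a_1,b_1]+\dots+[a_d,b_d]$. We always number the segments so that
\begin{equation}\label{E:order}
a_1\le\dots\le a_d,\qquad\text{and}\qquad b_j\ge b_{j+1}\ \text{ if }\ a_j=a_{j+1}.
\end{equation}
We define a second multisegment $\fh(\pi)$. Start with the empty multisegment and perform the following step for $j=d,d-1,\dots,1$. If some segments begin at $b_j+1$, replace a longest one, $[b_j+1,c]$, by $[b_j,c]$. Otherwise add the segment $[b_j,b_j]$. The result $\fh(\pi)$ plays the role of the highest derivative multisegment of \cite{C1}; compare the algorithms in \cite[Section 7]{CP}.

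A segment $[a,b]$ defines an indecomposable representation, supported on $a,\dots,b$, of the quiver $\dots\to c\to c+1\to\cdots$. Let $T=T(\pi)$ be the direct sum of these representations over the segments of $\fh(\pi)$. For a finite multiset $\beta$ of integers, let $\Gr_\beta(T)$ be the complex projective variety of subrepresentations $W\subseteq T$ such that $\dim (T/W)_c$ is the multiplicity of $c$ in $\beta$ for all $c$.

The derivative $\pi^{(i)}$ vanishes unless $i=kr$, and
\[
\pi^{(kr)}=\bigoplus_{|\beta|=k}\pi^\beta ,
\]
where the cuspidal support of $\pi^\beta$ is obtained from that of $\pi$ by deleting $\nu^c\delta$, $c\in\beta$.

\begin{theorem}[Theorems \ref{T:center} and \ref{T:main}]\label{T:intro}
For every irreducible $\pi$ and every $\beta$ of cardinality $k$, there is an isomorphism of algebras
\[
\End_{G_{n-k}}(\pi^\beta)\cong H^*(\Gr_\beta(T),\bC).
\]
Every endomorphism of $\pi^{(kr)}$ is given by an element of the Bernstein center of $G_{n-k}$.
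\end{theorem}

For $k=1$ the variety is a projective space, and the theorem is a known part of the branching rule for Hecke algebras; see \cite{GV} and \cite[Theorem 5.5.1]{Kl}. We know of no earlier determination of these algebras for general $k$.

An \emph{initial part} of $[a,b]$ is a segment $[a,c]$ with $a-1\le c\le b$. Let $N_\beta$ be the number of ways to choose an initial part of each segment of $\fh(\pi)$ so that their sum is $\beta$.

\begin{corollary}\label{C:intro}
\begin{enumerate}
\item $\dim\End(\pi^\beta)=N_\beta$. The indecomposable summands of $\pi^{(kr)}$ are exactly the $\pi^\beta$ with $|\beta|=k$ and $N_\beta\ne0$.
\item $\pi^\beta$ is irreducible if and only if $N_\beta=1$. Hence $\pi^{(kr)}$ is semisimple if and only if $N_\beta\le1$ whenever $|\beta|=k$.
\item All derivatives of $\pi$ are semisimple if and only if $b_1,\dots,b_d$ are distinct.
\item If $\pi^\beta\neq0$, the largest Jordan block of a uniformizer in the center of $G_{n-k}$ acting on $\pi^\beta$ has size $1+\dim\Gr_\beta(T)$.
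\end{enumerate}
\end{corollary}

The same variety describes the socle and the cosocle.

\begin{theorem}[Theorem \ref{T:socle}]\label{T:intro2}
The simple quotients of $\pi^\beta$ are in bijection with the irreducible components of $\Gr_\beta(T)$. The multisegment of a quotient is the Jordan type of an explicit nilpotent operator attached to a general point of the component.
\end{theorem}

Chan's classification is stated in terms of a removal process on multisegments, and its completeness is proved in \cite{C2} using branching laws. Theorem \ref{T:intro2} is a geometric counterpart, and its proof does not use that work.

\subsection{Method}
Chan and Wong \cite{CW} showed that a functor of Arakawa-Suzuki type turns the tensor product with $\bigwedge^k\bC^d$ into the $k$-th derivative. This suggests that the $k$-th and the $(d-k)$-th derivatives are dual. In Section \ref{S:level} we prove a form of this duality, which places all the endomorphism algebras inside one module $Y$ for the Hecke algebra of rank $d$. The central endomorphisms generate a submodule $Y^0$. The main step, in Section \ref{S:center}, is an induction showing that there are no others: an endomorphism outside $Y^0$ would produce another one, for a derivative involving fewer cuspidal representations. In Section \ref{S:grass} we show that $Y^0$ is the dual of a standard module, and so bring in Springer theory. Section \ref{S:socle} treats simple quotients.

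\section{Graded Hecke algebra}\label{S:hecke}

\subsection{Derivatives}
Let $\bH_n$ be the algebra generated by $\bC[S_n]$ and $\bC[x_1,\dots,x_n]$, where $s_j=(j,j+1)$ satisfies $s_jx_j=x_{j+1}s_j-1$ and commutes with $x_i$ for $i\ne j,j+1$. Its center $\cZ_n$ consists of the symmetric polynomials. For the filtration by polynomial degree, $\mathrm{gr}\,\bH_n=\bC[x_1,\dots,x_n]\rtimes S_n$. Unless stated otherwise, modules are finite-dimensional and the $x_j$ have integer eigenvalues. A \emph{weight} is a joint eigenvalue of $(x_1,\dots,x_n)$.

For $P\subseteq\{1,\dots,n\}$, let $e_P$ be the sign projector of the group of permutations of $P$. If $P$ consists of the last $k$ letters, put $D_kX=e_PX$. This is a module for $\bH_{n-k}\otimes\cZ_k$, where $\cZ_k$ acts in the last $k$ variables. The generalized eigenspaces of $\cZ_k$ give $D_kX=\bigoplus_{|\beta|=k}D_\beta X$.

The theory of types and Lusztig's reduction identify $\bH_n$-modules with the finite length representations of $G_n$ supported on the $\nu^c\delta$. We normalize this equivalence so that $\nu^c\delta$ corresponds to $x_1=c$. Jacquet functors become restriction functors, and $X'\times X$ becomes
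\[
X\circ X'=\bH_{n+n'}\otimes_{\bH_n\otimes\bH_{n'}}(X\boxtimes X').
\]
The Bernstein center and $\cZ_n$ have the same completions at the relevant points, so they give the same endomorphisms. By \cite[Theorems 4.2 and 6.6]{CS}, the $kr$-th derivative becomes $D_k$. Thus $\pi^\beta=D_\beta\pi$, and from now on we work with $\bH_n$.

Let $\pi$ be simple. The power sums in all $n$ variables act on it by scalars, so $\cZ_k$ and $\cZ_{n-k}$ have the same image in $\End(D_k\pi)$. In particular $\End(D_k\pi)=\prod_\beta\End(D_\beta\pi)$.

The anti-automorphism fixing all $s_j$ and $x_j$ defines a duality $X\mapsto X^*$. It fixes simple modules, commutes with $D_\beta$, and satisfies $(X\circ X')^*\cong X'^*\circ X^*$ \cite[Chapters 3 and 5]{Kl}. Hence $D_\beta\pi$ is a self-dual $\bH_{n-k}\otimes\cZ_k$-module, and its simple submodules and simple quotients are the same.

\begin{remark}\label{R:lines}
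An arbitrary irreducible representation is a product $\pi_1\times\dots\times\pi_l$ of representations supported on distinct lines $\nu^{\mathbb Z}\delta_i$. By the Leibniz rule, its derivatives are direct sums of the representations $\pi_1^{\beta_1}\times\dots\times\pi_l^{\beta_l}$, which have distinct cuspidal supports. Induction from distinct lines is fully faithful on representations of finite length. So all our results hold in general, with $\Gr_\beta(T)$ replaced by $\prod_i\Gr_{\beta_i}(T(\pi_i))$.
\end{remark}

\subsection{Standard modules}
Let $Z[a,b]$ be the one-dimensional module of weight $(a,\dots,b)$ on which the symmetric group acts trivially. Let $\St[a,b]$ be the one of weight $(b,\dots,a)$ on which it acts by the sign. Empty segments are ignored. The \emph{level} of $X$ is the largest $k$ with $D_kX\neq0$. We use the following facts from \cite[Sections 4 and 6--9]{Ze} and \cite{JS}.

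\begin{itemize}
\item[(Z1)] If $a_1\le\dots\le a_d$, then $Z(\fm)$ is the unique simple submodule of $\zeta(\fm)=Z[a_1,b_1]\circ\dots\circ Z[a_d,b_d]$. This gives a bijection between multisegments and simple modules.
\item[(Z2)] The module $\pi=Z(\fm)$ has level $d$, and $\pi^-:=D_d\pi$ is $Z(\fm^-)$, where $\fm^-=\sum[a_j,b_j-1]$. In the same way $e_{\{1,\dots,d\}}\pi\cong Z(\sum[a_j+1,b_j])$. In the two cases $\cZ_d$ acts by evaluation at the $b_j$ and at the $a_j$, respectively.
\item[(Z3)] Let $\fn=\Gamma_1+\dots+\Gamma_s$, with nondecreasing left ends, and put $\lambda(\fn)=\St(\Gamma_1)\circ\dots\circ\St(\Gamma_s)$. Factors with unlinked segments commute. The module $\lambda(\fn)$ has a unique simple quotient $L(\fn)$. Its composition factors are of the form $L(\fn')$, where $\fn'$ arises from $\fn$ by repeatedly replacing two linked segments by their union and intersection.
\item[(Z4)] The socle of $\lambda(\fn)$ is simple and generic. Equivalently, $\lambda(\fn)^*$ is generated by its sign vector, which is unique up to a scalar.
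\end{itemize}

We also use the Mackey theorem \cite[Section 3.5]{Kl}. It shows that the weights of $X\circ X'$, with multiplicities, are the shuffles of the weights of $X$ and of $X'$. If $X_1,\dots,X_d$ are one-dimensional, it gives a filtration of the restriction of $X_1\circ\dots\circ X_d$ to $\bH_{n-k}\otimes\bH_k$ with layers
\begin{equation}\label{E:mackey}
(X_1'\circ\dots\circ X_d')\boxtimes(X_1''\circ\dots\circ X_d'').
\end{equation}
There is one layer for each $(k_1,\dots,k_d)$ with sum $k$, where $X_j'\boxtimes X_j''$ is the restriction of $X_j$ in which $X_j''$ has $k_j$ letters. The sums $k_1+\dots+k_j$ are nondecreasing along the Bruhat order on double cosets. So the layers may be listed in increasing lexicographic order, beginning with the submodule.

For $S\subseteq\{1,\dots,d\}$, let $\fm_S$ be obtained from $\fm$ by replacing $b_j$ with $b_j-1$ for $j\in S$.

\begin{lemma}\label{L:layers}
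The module $D_k\zeta(\fm)$ has a filtration with layers $\zeta(\fm_S)$, $|S|=k$, on which $\cZ_k$ acts by evaluation at the $b_j$, $j\in S$. Every simple submodule or quotient of $D_kZ(\fm)$ is of the form $Z(\fm_S)$.
\end{lemma}
\begin{proof}
The second factor in (\ref{E:mackey}) contains the sign representation once if all $k_j\le1$, and does not contain it otherwise. The last assertion follows from (Z1) and duality.
\end{proof}

\subsection{Restricting the eigenvalues}
Let $J\subseteq\mathbb Z$. Write $\epsilon_tX$ for the sum of the generalized weight spaces of $X$ whose last $t$ entries lie in $J$. It is an $\bH_{n-t}\otimes\bH_t$-module. Part (1) of the next lemma adapts a standard argument for a single eigenvalue \cite{GV}.

\begin{lemma}\label{L:levi}
Let $\pi$ be simple, and let $t$ be maximal with $\epsilon_t\pi\ne0$.
\begin{enumerate}
\item $\epsilon_t\pi$ is a simple module $\pi^J\boxtimes\pi_J$.
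\item Suppose all elements of $\beta$ lie in $J$. If $\tau$ is a simple submodule of $D_\beta\pi$, then $\tau^J\cong\pi^J$ and $\tau_J$ embeds in $D_\beta\pi_J$. There is an injective homomorphism of $\cZ_k$-algebras $\End(D_\beta\pi)\to\End(D_\beta\pi_J)$.
\item Let $J=[c,\infty)$ and $\pi=L(\fn'+\fn'')$, where $\fn'$ consists of the segments beginning below $c$. Then $\pi^J=L(\fn')$ and $\pi_J=L(\fn'')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a simple submodule $\pi^J\boxtimes\pi_J$ of $\epsilon_t\pi$. By maximality of $t$, no weight of $\pi^J$ ends in an element of $J$. Considering shuffles gives $\epsilon_t(\pi^J\circ\pi_J)=\pi^J\boxtimes\pi_J$. Since $\pi$ is a quotient of $\pi^J\circ\pi_J$, the claim follows.

(2) The $\bH_k$-translates of $\tau$ span a module containing some $\tau\boxtimes\sigma$, where $\sigma$ has eigenvalues in $J$. So $\pi$ is a quotient of $\tau\circ\sigma$, and considering shuffles gives $\epsilon_{t-k}\tau\ne0$. Also $\epsilon_{t-k+1}\tau=0$, by maximality of $t$. Hence
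\[
\tau^J\boxtimes\tau_J=\epsilon_{t-k}\tau\subseteq\epsilon_{t-k}D_\beta\pi=\pi^J\boxtimes D_\beta\pi_J .
\]
The exact functor $\epsilon_{t-k}$ gives the homomorphism of algebras. It is injective because the functor kills no nonzero submodule of $D_\beta\pi$.

(3) Every weight of $\lambda(\fn')$ ends below $c$. Let $t'$ be the total length of $\fn''$. The module $X=\lambda(\fn')\circ\lambda(\fn'')$ then satisfies $\epsilon_{t'+1}X=0$, and it is generated by $\epsilon_{t'}X=\lambda(\fn')\boxtimes\lambda(\fn'')$. Since $\pi$ is a quotient of $X$, we have $t=t'$, and $\epsilon_t\pi$ is the simple quotient of $\epsilon_tX$.
\end{proof}

\section{Modules of bounded level}\label{S:level}

\subsection{Two consequences of Schur-Weyl duality}
Fix $d$ and let $V=\bC^d$. Modules of level at most $d$ are the modules for the quotient $\overline{\bH}_n$ of $\bH_n$ by the ideal generated by the $e_P$ with $|P|=d+1$. The corresponding quotient of $\bC[S_n]$ is $\End_{GL(V)}(V^{\otimes n})$.

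\begin{lemma}\label{L:zigzag}
If $|P|=|Q|=d$, then $e_Pe_Qe_P=c\,e_Pe_{Q\setminus P}$ in $\overline{\bH}_n$ for a scalar $c\neq0$.
\end{lemma}
\begin{proof}
We compute in $V^{\otimes(P\cup Q)}$. The projector $e_Pe_{Q\setminus P}$ has irreducible image $\bigwedge^dV\otimes\bigwedge^{|Q\setminus P|}V$, and $e_Pe_Qe_P$ absorbs it on both sides. This gives the identity for some $c$.

As $e_P$ and $e_Q$ are orthogonal projections, it remains to see that $e_Qe_P\ne0$. Let $v$ be a basis tensor whose factors in the positions $P$ are distinct, and likewise for $Q$. Permutations $w$ of $P$ and $w'$ of $Q$ satisfy $wv=w'v$ only if $w=w'$. Hence $\langle e_Pv,e_Qv\rangle>0$.
\end{proof}

\begin{lemma}\label{L:corner}
Let $P=\{1,\dots,d\}$ and $e=e_P$. Then $e\overline{\bH}_ne$ is the image of $\cZ_d\otimes\bH_{n-d}$. Suppose that $X$ and $X'$ have level at most $d$, and that all simple quotients of $X$ and all simple submodules of $X'$ have level $d$. Then
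\[
\Hom_{\bH_n}(X,X')=\Hom_{\cZ_d\otimes\bH_{n-d}}(eX,eX').
\]
\end{lemma}
\begin{proof}
By induction on the degree, it suffices to prove the first assertion for $\mathrm{gr}\,\bH_n$. Consider $ewfe$, where $w\in S_n$ and $f$ is a monomial. Put $P_0=P\cap w^{-1}P$.

A variable $x_j$ with $j\notin P$ can be moved out to the right. A variable with $j\in P\setminus P_0$ can be moved out to the left, where it becomes $x_{w(j)}$ with $w(j)\notin P$. We may therefore assume that $f$ involves only the variables in $P_0$.

Permuting these variables does not change $ewfe$, so we may symmetrize $f$. A power sum over $P_0$ is a power sum over $P$, which lies in $\cZ_d$, minus a power sum over $P\setminus P_0$, which can be moved out. This leaves $ewe$. It is an endomorphism of the $GL(V)$-module $\bigwedge^dV\otimes V^{\otimes(n-d)}$, so it comes from $\bC[S_{n-d}]$.

For the second assertion, note that $\overline{\bH}_ne\otimes_{e\overline{\bH}_ne}eX\to X$ is surjective, and that $e$ kills its kernel. A map $eX\to eX'$ induces a map from this tensor product to $X'$. It vanishes on the kernel, by the assumption on $X'$.
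\end{proof}

For $\pi=Z(\fm)$, put $\fm^\sharp=\sum[a_j-1,b_j]$ and $\pi^\sharp=Z(\fm^\sharp)$. Note that $\fh(\pi^\sharp)=\fh(\pi)$. Also, $(\pi^\sharp)^-$ is $\pi$ with all $x_j$ shifted by $-1$.

\begin{corollary}\label{C:sharp}
For $0\le k\le d$, the $\cZ_k$-algebras $\End(D_k\pi^\sharp)$ and $\End(D_k\pi)$ are isomorphic. The module $Z(\fm^\sharp_S)$ embeds in $D_k\pi^\sharp$ if and only if $Z(\fm_S)$ embeds in $D_k\pi$.
\end{corollary}
\begin{proof}
Each $\fm^\sharp_S$ has $d$ nonempty segments. By Lemma \ref{L:layers}, we may apply Lemma \ref{L:corner} to $D_k\pi^\sharp$ and $Z(\fm_S^\sharp)$. By (Z2), the projector $e$ sends them to $D_k\pi$ and $Z(\fm_S)$, and $\cZ_d$ acts on both by evaluation at the $a_j-1$.
\end{proof}

\subsection{The multiplicity space of the highest derivative}
We call $\pi=Z(\fm)$ \emph{long} if all segments of $\fm$ have length at least $2$, that is, if $\pi=\sigma^\sharp$ for some $\sigma$. For such $\pi$, put
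\[
Y=\Hom_{\bH_{n-d}}(\pi^-,\pi).
\]
This is a module for $\bH_d$, acting in the last $d$ letters. Its center acts by evaluation at $b_1,\dots,b_d$. The inclusion $\iota:\pi^-\to\pi$ is a sign vector in $Y$. We put $Y^0=\bH_d\iota$.

For any $\bH_d$-module $N$, write $N_k=D_{d-k}D_kN$ and $N_\beta=D_{d-k}D_\beta N$, where $k=|\beta|$.

\begin{proposition}\label{P:dual}
Let $\pi$ be long and $0\le k\le d$.
\begin{enumerate}
\item The subspace $\pi^-$ generates the $\bH_{n-k}$-module $D_k\pi$.
\item The map $\Theta:\End(D_k\pi)\to Y_k$, $\phi\mapsto\phi\circ\iota$, is an isomorphism of $\cZ_k$-modules.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $n\ge2d$. Divide the last $2d$ letters into four consecutive blocks, numbered $1,2,3,4$, of sizes $d-k,k,d-k,k$. In this proof $e_4$, $e_{23}$, and so on denote the sign projectors of the indicated unions of blocks. Thus $D_k\pi=e_4\pi$ and $\pi^-=e_{34}\pi$.

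(1) Lemma \ref{L:zigzag} gives $e_{23}e_4\pi\subseteq e_{23}e_{34}\pi$. So $e_{23}$ kills the quotient of $D_k\pi$ by the submodule generated by $\pi^-$. All simple quotients of $D_k\pi$ have level $d$, by Lemma \ref{L:layers}. Hence this quotient is zero.

(2) The map $\Theta$ is $\cZ_k$-linear, and it is injective by (1). We bound the dimension of $Y_k$. An element of $Y_k$ is an $\bH_{n-d}$-map $\psi:e_{34}\pi\to e_3e_4\pi$. It gives an $\bH_{n-d-k}$-map
\[
\psi^\flat=e_{23}\psi:\ e_2e_{34}\pi\to e_{23}e_4\pi .
\]
The source is $D_k\pi^-$. The permutation exchanging blocks $2$ and $4$ identifies the target with the source.

Suppose $\psi^\flat=0$. Since $\psi$ commutes with $e_2$, we have $e_{23}\psi=0$ on all of $\pi^-$. Since $\psi$ commutes with $e_{12}$, Lemma \ref{L:zigzag} gives
\[
c\,\psi e_{12}=c\,e_{12}e_3\psi=e_{12}e_{23}e_{12}\psi=e_{12}e_{23}\psi e_{12}=0 .
\]
But $\pi^-$ is simple of level $d$, so $\psi=0$. Therefore $\dim Y_k\le\dim\End(D_k\pi^-)$.

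Finally, write $\pi=\sigma^\sharp$. Then $\pi^-$ is a shift of $\sigma$, so $\dim\End(D_k\pi^-)=\dim\End(D_k\pi)$ by Corollary \ref{C:sharp}. Hence $\Theta$ is bijective.
\end{proof}

\section{The action of the center}\label{S:center}

The aim of this section is the following result.

\begin{theorem}\label{T:center}
For every simple $\bH_n$-module $\pi$, the map $\cZ_k\to\End(D_k\pi)$ is surjective. Hence so is the map $\cZ_{n-k}\to\End(D_k\pi)$.
\end{theorem}

We need two observations on $\bH_d$-modules. For a composition $\mathbf c=(c_1,\dots,c_l)$ of $d$, let $e_{\mathbf c}$ be the sign projector of $\prod S_{c_i}$, and let $\cZ_{\mathbf c}=\bigotimes\cZ_{c_i}$. Then
\begin{equation}\label{E:cyclic}
e_{\mathbf c}\bH_de_{(d)}=\cZ_{\mathbf c}e_{(d)}.
\end{equation}
This is clear in $\mathrm{gr}\,\bH_d$, and it follows in $\bH_d$ by induction on the degree.

\begin{lemma}\label{L:two}
Let $N$ be an $\bH_d$-module with eigenvalues in a finite set $J$. If $N_k\neq0$ for some $k$, then $N_\gamma\ne0$ for some multiset $\gamma$ with elements in $J\setminus\{\min J\}$.
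\end{lemma}
\begin{proof}
By exactness we may assume that $N=Z(\fn)$ is simple. Since $\zeta(\fn)_k\ne0$, Lemma \ref{L:layers} shows that the segments of $\fn$ have length at most $2$. Suppose that $l$ of them have length $2$, so that there are $d-l$ segments in all.

Applying (Z2) twice gives $D_lD_{d-l}N\ne0$. The projectors $e_{(l,d-l)}$ and $e_{(d-l,l)}$ are conjugate, so $N_l\ne0$. Only one layer of $D_l\zeta(\fn)$ survives $D_{d-l}$, namely the one in which all segments $[a,a+1]$ are shortened. Thus $N_l=N_\gamma$, where $\gamma$ consists of the right ends $a+1$ of these segments. None of them is $\min J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:center}]
We prove the following statement by induction on the size of a finite set $J\subset\mathbb Z$: \emph{for every simple module $\pi$, of any rank, and every $\beta$ with elements in $J$, the map $\cZ_{|\beta|}\to\End(D_\beta\pi)$ is surjective.} This suffices, because the projections onto the summands $D_\beta\pi$ come from $\cZ_{|\beta|}$. For $J=\emptyset$ the statement is Schur's lemma.

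Let $J\ne\emptyset$ and $k=|\beta|$. By Lemma \ref{L:levi}(2) we may replace $\pi$ by $\pi_J$, and then by $(\pi_J)^\sharp$ in view of Corollary \ref{C:sharp}. So we assume that $\pi$ is long and that all $b_j$ lie in $J$. Then $Y$ has eigenvalues in $J$.

Let $\gamma$ have elements in $J\setminus\{\min J\}$. By the induction hypothesis and Proposition \ref{P:dual},
\[
Y_\gamma=\Theta(\End(D_\gamma\pi))\subseteq\cZ_{|\gamma|}\,\iota\subseteq Y^0 .
\]
Thus $(Y/Y^0)_\gamma=0$ for all such $\gamma$, and Lemma \ref{L:two} gives $(Y/Y^0)_k=0$. By (\ref{E:cyclic}),
\[
Y_k=Y^0_k=(\cZ_{d-k}\otimes\cZ_k)\iota=\cZ_k\iota ,
\]
where the last equality holds because $\cZ_d$ acts by scalars. Proposition \ref{P:dual} now shows that $\cZ_k$ maps onto $\End(D_k\pi)$.
\end{proof}

\section{Quiver Grassmannians}\label{S:grass}

\subsection{The module $Y^0$}

\begin{proposition}\label{P:Y0}
If $\pi$ is long, then $Y^0\cong\lambda(\fh(\pi))^*$.
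\end{proposition}
\begin{proof}
Write $[b]$ for the $\bH_1$-module with $x_1=b$. We first embed $Y^0$ in $I=[b_1]\circ\dots\circ[b_d]$.

Embed $\pi$ in $\zeta(\fm)$ and use the filtration (\ref{E:mackey}) with $k=d$. Let $\mathcal F'\subset\mathcal F$ be the two steps whose quotient is the layer of $(1,\dots,1)$. This layer is $\zeta(\fm^-)\boxtimes I$. Every other layer has some $k_j\ge2$ and is killed by $D_d$. Hence $\pi^-\subseteq\mathcal F$, and so $Y^0\subseteq\Hom(\pi^-,\mathcal F)$.

We claim that $\Hom(\pi^-,\mathcal F')=0$. Otherwise, by (Z1), some layer of $\mathcal F'$ satisfies $\sum[a_i,b_i-k_i]=\fm^-$. The first index $j$ with $k_j\ne1$ has $k_j=0$. After cancelling the first $j-1$ segments, we get $[a_j,b_j]=[a_i,b_i-1]$ for some $i\ge j$. This contradicts (\ref{E:order}).

Consequently $Y^0$ embeds in $\Hom(\pi^-,\zeta(\fm^-))\otimes I=I$. Its image is generated by the sign vector of $I$, which is unique up to a scalar. By (Z4), it now suffices to embed $\lambda(\fh(\pi))^*$ in $I$.

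We follow the recursion defining $\fh(\pi)$. Suppose that the step for $b$ turns $\fh'$ into $\fh$. We need an embedding of $\lambda(\fh)^*$ in $[b]\circ\lambda(\fh')^*$. The factors of $\lambda(\fh')^*$ have nonincreasing left ends, and $[b]$ commutes with those beginning above $b+1$. If no segment begins at $b+1$, the two modules are therefore isomorphic. Otherwise, put a longest segment $[b+1,c]$ first among those beginning at $b+1$. Then $\St[b,c]$ embeds in $[b]\circ\St[b+1,c]$, and it commutes with $\St[b+1,c']$ for $c'\le c$. This gives the embedding.
\end{proof}

\subsection{Standard modules and cohomology}
We regard a representation $T$ of our quiver as a graded vector space with an operator $y$ of degree $1$. Its indecomposable summands are called \emph{strings}, and their supports form a multisegment, the \emph{type} of $T$.

Let $T$ have type $\fh=\Gamma_1+\dots+\Gamma_s$ and dimension $d$. Let $\Fl_{\mathbf c}(T)$ be the variety of flags of subrepresentations $0=W_0\subseteq\dots\subseteq W_l=T$ with $\dim W_i/W_{i-1}=c_i$. Define
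\[
\kappa:\cZ_{\mathbf c}\to H^*(\Fl_{\mathbf c}(T))
\]
by substituting the elements $c+\xi$ for the $i$-th group of variables. Here $c\in\mathbb Z$, and $\xi$ runs over the Chern roots of the tautological bundle $(W_i/W_{i-1})_c$.

The next proposition is a form of the geometric construction of standard modules \cite[Chapter 8]{CG}. We deduce it from the following theorem of Springer theory. Let $y$ be a nilpotent endomorphism of a vector space, $\mathcal P$ a partial flag variety of that space, and $\mathcal P_y$ the subvariety of $y$-stable flags. Then $H^*(\mathcal P)\to H^*(\mathcal P_y)$ is surjective. For complete flags this is due to Spaltenstein (see \cite{HS}). The general case follows by taking Weyl group invariants \cite{BM}.

\begin{proposition}\label{P:coh}
The map $\kappa$ is surjective, and its kernel is the annihilator in $\cZ_{\mathbf c}$ of the sign vector $v$ of $\lambda(\fh)^*$.
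\end{proposition}
\begin{proof}
Let $t\in\bC^\times$ act on $T_c$ by $t^c$. Then $\Fl_{\mathbf c}(T)=(\mathcal P_y)^{\bC^\times}$. Both $\mathcal P$ and $\mathcal P_y$ have even cohomology, so restriction is also surjective in equivariant cohomology. By the localization theorem, $H^*(\mathcal P^{\bC^\times})\to H^*(\Fl_{\mathbf c}(T))$ is surjective.

The components of $\mathcal P^{\bC^\times}$ are products of flag varieties, indexed by the graded dimensions of the $W_i/W_{i-1}$. These data define distinct maximal ideals of $\cZ_{\mathbf c}$. The completion at such an ideal is the ring of power series in the $\xi$ that are symmetric for each pair $(i,c)$ separately. By the Chinese remainder theorem, $\cZ_{\mathbf c}$ maps onto $H^*(\mathcal P^{\bC^\times})$. Hence $\kappa$ is surjective.

To find the kernel we deform both sides over $R=\bC[[z_1,\dots,z_s]]$. Consider the ways of cutting each $\Gamma_j$ into $l$ consecutive, possibly empty, pieces, numbered from its right end, so that the $i$-th pieces have total length $c_i$. Each way defines a character $R\otimes\cZ_{\mathbf c}\to R$. It substitutes for the $i$-th group of variables the elements $c+z_j$, for all $j$ and all $c$ in the $i$-th piece of $\Gamma_j$. These characters are distinct. Let $\mathfrak b$ be the intersection of their kernels.

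The torus $(\bC^\times)^s$ scales the strings of $T$. Its fixed points in $\Fl_{\mathbf c}(T)$ correspond to the ways of cutting. As the cohomology is even, the equivariant cohomology with scalars extended to $R$ is free, and it embeds in that of the fixed points. By Nakayama's lemma, the equivariant version of $\kappa$ maps onto it. So it is $(R\otimes\cZ_{\mathbf c})/\mathfrak b$.

On the other side, add $z_j$ to the action of the variables on the factor $\St(\Gamma_j)$ of $\lambda(\fh)^*$. This gives an $R\otimes\bH_d$-module $\widetilde\lambda$ that is free over $R$. By (Z4) and Nakayama's lemma, it is generated by a sign vector $\widetilde v$. By (\ref{E:cyclic}), $e_{\mathbf c}\widetilde\lambda=(R\otimes\cZ_{\mathbf c})\widetilde v$. The Mackey filtration of this module has layers of rank one, given by the above characters, each occurring once. So its annihilator is $\mathfrak b$, and $e_{\mathbf c}\widetilde\lambda\cong(R\otimes\cZ_{\mathbf c})/\mathfrak b$.

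Setting all $z_j=0$ gives $e_{\mathbf c}\lambda(\fh)^*\cong H^*(\Fl_{\mathbf c}(T))$ as $\cZ_{\mathbf c}$-modules, with $v\mapsto1$.
\end{proof}

\subsection{Endomorphism algebras}

\begin{theorem}\label{T:main}
Let $\pi$ be simple and $T=T(\pi)$. Then $\End(D_\beta\pi)\cong H^*(\Gr_\beta(T))$ as $\cZ_k$-algebras.
\end{theorem}
\begin{proof}
Both sides vanish if $k>d$. For $k\le d$ we may assume that $\pi$ is long, by Corollary \ref{C:sharp}. By Theorem \ref{T:center} and Proposition \ref{P:dual}, $\End(D_k\pi)$ is the quotient of $\cZ_k$ by the annihilator of $\iota$, and $Y^0_k=\cZ_k\iota$. By Propositions \ref{P:Y0} and \ref{P:coh}, this quotient is the cohomology ring of
\[
\Fl_{(d-k,k)}(T)=\coprod_{|\beta|=k}\Gr_\beta(T).
\]
Now take the generalized $\beta$-eigenspace of $\cZ_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:intro}]
(1) The cohomology of $\Gr_\beta(T)$ is even, so its dimension is the number of torus fixed points, which is $N_\beta$. If it is nonzero, it is a quotient of $\cZ_k$ supported at one maximal ideal. Hence it is a local ring, and $\pi^\beta$ is indecomposable.

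(2) A simple quotient of $\pi^\beta$ is also a submodule, so it is the image of an endomorphism. If $N_\beta=1$, this endomorphism is a nonzero scalar, so $\pi^\beta$ is simple. The converse is Schur's lemma.

(3) The elements of the segments of $\fh(\pi)$ are $b_1,\dots,b_d$. If these segments are disjoint, then $N_\beta\le1$ for all $\beta$. If two of them, beginning at $a$ and $a'$, contain $c$, then $[a,c]+[a',c-1]$ and $[a,c-1]+[a',c]$ give the same $\beta$.

(4) The uniformizer acts by a nonzero multiple of $\exp(\alpha(x_1+\dots+x_{n-k}))$ for a constant $\alpha\neq0$. Up to an additive constant, the sum of the variables corresponds to $-c_1(T/W)$. The class $c_1(T/W)$ is ample, so its last nonzero power has exponent $\dim\Gr_\beta(T)$.
\end{proof}

\section{Simple quotients and irreducible components}\label{S:socle}

\subsection{Commuting operators}
Consider the variety of pairs of commuting operators $u,y$, of degrees $-1$ and $1$, on a fixed graded vector space. Its points are graded $\bC[u,y]$-modules $M$. Each of the two operators has a type, which is a multisegment. The irreducible components of this variety are the closures $C(\pi)$ of the loci where $u$ has type $\fm$, for $\pi=Z(\fm)$. If $\pi=L(\fn)$, then $C(\pi)$ is also the closure of the locus where $y$ has type $\fn$ \cite{MW}; see also \cite[Section 4]{LM2}.

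Fix $u$ of type $\fm$, and let $v_i$, of degree $b_i$, generate the $i$-th string. The possible $y$ form a vector space with a basis indexed by the pairs $(i,j)$ with $a_i<a_j\le b_i+1\le b_j$. The basis element $(i,j)$ sends $v_i$ to $u^{b_j-b_i-1}v_j$ and kills the other generators. This has two consequences.

\begin{itemize}
\item[(G1)] If $M$ is general in $C(\pi)$, then $uM$ is general in $C(\pi^-)$. Indeed, each basis element for $\fm^-$ is the restriction of one for $\fm$.
\item[(G2)] If $M$ is general in $C(\pi)$, then $M/uM\cong T(\pi)$.
\end{itemize}

To see (G2), note that by (\ref{E:order}) the vector $yv_i\in M/uM$ is a general vector of degree $b_i+1$ in the span of $v_{i+1},\dots,v_d$. Decompose this span into strings. After adding a vector of the span to $v_i$, we may assume that $yv_i$ is a general combination of the generators of the strings beginning at $b_i+1$. If there are such strings, it can replace the generator of a longest one. This is the recursion defining $\fh(\pi)$.

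\begin{theorem}\label{T:socle}
Let $M$ be general in $C(\pi)$ and $T=M/uM$. For an irreducible component $K$ of $\Gr_\beta(T)$, let $\fm_K$ be the type of $u$ on the preimage in $M$ of a general $W\in K$. Then the $\fm_K$ are distinct, and both the socle and the cosocle of $D_\beta\pi$ are isomorphic to $\bigoplus_KZ(\fm_K)$.
\end{theorem}

We first note that the socle is multiplicity-free, as is known from branching laws (see \cite{C1}). By Theorem \ref{T:center}, every endomorphism of $D_\beta\pi$ is self-adjoint for the bilinear form given by self-duality. So its kernel determines its image. Composing a fixed surjection $D_\beta\pi\to\tau$ with the various embeddings of $\tau$, we see that they all have the same image.

It remains to compare simple submodules with components. We do so in both directions.

\subsection{From submodules to components}
Write $\pi\rightsquigarrow\tau$ if the following holds. For all dense open subsets $U\subseteq C(\pi)$ and $U'\subseteq C(\tau)$ that are stable under change of basis, some $M\in U$ has a submodule $N\supseteq uM$ isomorphic to a point of $U'$.

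The second case in the next proof is in the spirit of Chan's double derivative theorem \cite{C1}.

\begin{proposition}\label{P:open}
If $\tau$ is a simple submodule of $D_\beta\pi$, then $\pi\rightsquigarrow\tau$.
\end{proposition}
\begin{proof}
This is clear if $\beta$ is empty. Otherwise let $c=\min\beta$. We use induction on the level $d$ of $\pi$.

\emph{Case 1: some $b_j$ is smaller than $c$.} Put $J=[c,\infty)$. Fix $y$ of the type that is general in $C(\pi)$. Write $M=M'\oplus M_J$, where $M'$ is the sum of the $y$-strings beginning below $c$. The subspace $M'$ is generated under $y$ by the degrees below $c$, so every commuting $u$ preserves it. Thus $u$ is the same as an arbitrary triple of maps
\[
u':M'\to M',\qquad h:M_J\to M',\qquad u_J:M_J\to M_J
\]
of degree $-1$ commuting with $y$.

For general $u$, the quotient $M_J$ is general in $C(\pi_J)$, by Lemma \ref{L:levi}(3). So $\pi_J$ has level $\dim M/(uM+M')$. This is less than $d$, since $M'$ contains $v_j$. By Lemma \ref{L:levi}(2) and induction, $\tau^J\cong\pi^J$ and $\pi_J\rightsquigarrow\tau_J$. In particular, the same description by triples applies to $\tau$, with the same $M'$.

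Given $U$ and $U'$, fix a general $u'$. For general $M_J\in C(\pi_J)$, a general $h$ gives a point of $U$. The same holds for $\tau_J$ and $U'$. Since $\pi_J\rightsquigarrow\tau_J$, we can choose $M_J$ and $N_J$, general in this sense, with $u_JM_J\subseteq N_J\subseteq M_J$.

The restriction map $h\mapsto h|_{N_J}$ is surjective. Indeed, the part of $M'$ in degrees at least $c-1$, shifted by one, is a sum of strings beginning at $c$. These are injective among representations supported in $J$. So for general $h$ we have both $M\in U$ and $N=M'\oplus N_J\in U'$. Clearly $uM\subseteq N$.

\emph{Case 2: $c$ is the smallest $b_j$.} Write $\tau=Z(\fm_S)$, so that $\beta$ consists of the $b_j$, $j\in S$. Let $\pi^+$ be the simple module whose multisegment is obtained from $\fm$ by replacing $b_j$ with $b_j+1$ for $j\notin S$. It has level $d$, and $(\pi^+)^-=\tau$.

By Corollary \ref{C:sharp} and duality, there is a surjection $D_k\pi^\sharp\to Z(\fm_S^\sharp)$. By Proposition \ref{P:dual}(1), it restricts to a nonzero map $(\pi^\sharp)^-\to D_{d-k}Z(\fm^\sharp_S)$. Shifting all $x_i$ by $1$, we obtain an embedding
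\[
\pi\hookrightarrow D_\gamma\pi^+,\qquad\gamma=\{b_j+1:j\notin S\}.
\]
One segment of $\pi^+$ ends at $c$, and all elements of $\gamma$ exceed $c$. So $\pi^+\rightsquigarrow\pi$, either by Case 1 or because $\gamma$ is empty.

By (G1) we can therefore find $M^+\in C(\pi^+)$ and a submodule $M\supseteq uM^+$ with $M\in U$ and $uM^+\in U'$. Then $N=uM^+$ satisfies $uM\subseteq N\subseteq M$.
\end{proof}

\subsection{From components to submodules}
For quiver representations, write $\hom(A,B)=\dim\Hom(A,B)$.

\begin{lemma}\label{L:tangent}
Let $W$ be a general point of a component $K$ of $\Gr_\beta(T)$, and let $Q=T/W$. Then $K$ is the closure of the set of subrepresentations isomorphic to $W$, and
\[
\hom(W,T)=\hom(W,W)+\hom(W,Q).
\]
\end{lemma}
\begin{proof}
The subrepresentations isomorphic to $W$ are the images of the injective maps $W\to T$. They form an irreducible set of dimension $\hom(W,T)-\hom(W,W)$. There are finitely many types, so this set is dense in $K$.

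We may assume that $W$ is a smooth point of the reduced variety $\Gr_\beta(T)$. Its tangent space is contained in $\Hom(W,Q)$, and we must prove equality. Write $Q=\bigoplus Q_i$ as a sum of strings with nondecreasing left ends, so that $\Ext^1(Q_i,Q_j)=0$ for $i\ge j$. Let $f_i:T\to Q_i$ be the projections, and let $W^j=\bigcap_{i<j}\ker f_i$.

Since $W^j/W=\bigoplus_{i\ge j}Q_i$, any $g:W\to Q_j$ extends to $\widetilde g:W^j\to Q_j$. For $t$ near $0$, the kernel of
\[
(f_j-t\widetilde g,f_{j+1},f_{j+2},\dots):W^j\to\bigoplus_{i\ge j}Q_i
\]
describes a curve in $\Gr_\beta(T)$ with tangent vector $g$. These vectors span $\Hom(W,Q)$.
\end{proof}

\begin{proposition}\label{P:count}
The number of components of $\Gr_\beta(T)$ is at most the number of simple submodules of $D_\beta\pi$.
\end{proposition}
\begin{proof}
By Corollary \ref{C:sharp} we may assume that $\pi$ is long. Write $\Fl(T)$ for the variety of complete flags of subrepresentations. Let $p$ send a flag to its member of codimension $k$. Propositions \ref{P:Y0} and \ref{P:coh} identify $Y^0$ with $H^*(\Fl(T))$, and $\Theta$ with $p^*$. The homology of $\Fl(T)$ is spanned by algebraic cycles, for any $T$ \cite[Theorem 3.9]{DLP}. As $p^*$ is injective, the same holds for $\Gr_\beta(T)$.

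Let $K,W,Q$ be as in Lemma \ref{L:tangent}. Then $p^{-1}(W)=\Fl(W)\times\Fl(Q)$. Let $\fa_W$ and $\fa_Q$ be the kernels of $\kappa$ for the two factors. They are ideals of polynomials in the first $d-k$ and in the last $k$ variables of $\bH_d$, respectively.

\emph{Step 1: a simple submodule attached to $K$.} Let $\phi_K\in H^{2\dim K}(\Gr_\beta(T))$ be the class supported at the smooth point $W$ with $\langle\phi_K,[K]\rangle=1$. The class $p^*\phi_K$ is supported on $p^{-1}(W)$, so it is killed by $\fa_W$ and $\fa_Q$.

Regard $\phi_K$ as an endomorphism of $D_\beta\pi$. It comes from $\cZ_k$, so its image is self-dual. Choose a simple submodule $\tau$ of this image. It is also a quotient of the image. Hence there is an endomorphism $\phi_\tau$ with image $\tau$ and with $\ker\phi_K\subseteq\ker\phi_\tau$. Up to a scalar, $\phi_\tau$ depends only on $\tau$, because the socle and cosocle are multiplicity-free.

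The ideals $\fa_W$ and $\fa_Q$ also kill $\Theta(\phi_\tau)$. Indeed, an element $f\in\fa_W$ lies in $\bH_{n-k}$, so it kills $\Theta(\phi)$ exactly when $f\pi^-\subseteq\ker\phi$. An element $f\in\fa_Q$ commutes with $\bH_{n-k}$, so by Proposition \ref{P:dual}(1) it kills $\Theta(\phi)$ exactly when it kills the image of $\phi$.

\emph{Step 2: comparison of ideals.} Choose an irreducible subvariety $K'\subseteq\Gr_\beta(T)$ of least dimension with $\langle\phi_\tau,[K']\rangle\neq0$, in a way that depends only on $\tau$. Then $\phi_\tau$ has no terms of degree less than $2\dim K'$. Let $W'$ be general in $K'$, and let $Q'=T/W'$. We claim that $\fa_W\subseteq\fa_{W'}$ and $\fa_Q\subseteq\fa_{Q'}$.

Let $E\subseteq\Fl(W')\times\Fl(Q')$ be an irreducible subvariety. Over a generically finite cover of an open subset of $K'$, the tautological subrepresentation and quotient can be identified with $W'$ and $Q'$. This spreads $E$ out to a subvariety $\widetilde E\subseteq p^{-1}(K')$. Its general fiber is a union of $m\ge1$ translates of $E$ under the connected group $\Aut W'\times\Aut Q'$. For $f\in\fa_W\cup\fa_Q$, the projection formula gives
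\[
0=\langle\kappa(f)\,p^*\phi_\tau,[\widetilde E]\rangle=m\,\langle\kappa(f),[E]\rangle\,\langle\phi_\tau,[K']\rangle .
\]
As $E$ is arbitrary, $\kappa(f)$ vanishes on $\Fl(W')\times\Fl(Q')$. This proves the claim.

\emph{Step 3: $\tau$ determines $K$.} We write $\lambda(W)$ for the standard module attached to the type of $W$. By (Z4) and Proposition \ref{P:coh}, $\lambda(W)^*$ is the quotient of $\bH_{d-k}e_{(d-k)}$ by $\fa_We_{(d-k)}$. So it maps onto $\lambda(W')^*$.

By (Z3), $W'$ arises from $W$ by repeatedly replacing the direct sum of two strings by a non-split extension. Such a step cannot increase $\hom(A,\,\cdot\,)$ for any $A$, and it decreases it when $A$ is the quotient string. Hence $\hom(W,W')\le\hom(W,W)$, with equality only if $W'\cong W$. In the same way $\hom(W,Q')\le\hom(W,Q)$. By Lemma \ref{L:tangent},
\[
\hom(W,T)\le\hom(W,W')+\hom(W,Q')\le\hom(W,W)+\hom(W,Q)=\hom(W,T).
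\]
So $W\cong W'$. Thus $\tau$ determines the type of $W$, and hence $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:socle}]
For a simple submodule $\tau$, let $U_\tau$ be the set of points of $C(\tau)$ that lie on no other component and where $u$ has the general type. It is open in the whole commuting variety. Hence the set $\Omega_\tau$ of those $W\in\Gr_\beta(T)$ whose preimage in $M$ belongs to $U_\tau$ is open.

The condition $\Omega_\tau\ne\emptyset$ is constructible in $M$, so by Proposition \ref{P:open} it holds for general $M$. The sets $\Omega_\tau$ are disjoint, and each contains the general point of at least one component. By Proposition \ref{P:count}, each meets exactly one component, and every component occurs.
\end{proof}

\subsection{Examples}
Suppose that $\pi$ is a ladder, so that the $a_j$ and the $b_j$ both increase strictly. Then the strings of $T$ are the maximal intervals in $\{b_1,\dots,b_d\}$, and each $\Gr_\beta(T)$ is empty or a point. Hence $D_k\pi$ is the direct sum of the $Z(\fm_S)$, over the sets $S$ of size $k$ for which the new right ends still increase strictly. This recovers the formulas of \cite{LM} and \cite[Corollary 7.2]{CS}.

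If $\pi=\delta\times\dots\times\delta$, then $T=\bC^n$ is concentrated in one degree. So $\End(\pi^{(kr)})$ is the cohomology ring of the Grassmannian of $k$-dimensional quotients of $\bC^n$.

Finally, let $\fm=[1,2]+2[1,1]+[2,2]$ and $\beta=\{1,2\}$. Then $T$ is a map $\bC^2\to\bC^2$ of rank one, and $\Gr_\beta(T)$ consists of two projective lines meeting at a point. So $\pi^\beta$ is indecomposable, with endomorphism algebra $\bC[s,t]/(s,t)^2$. It has two simple quotients, $Z([1,2]+[1,1])$ and $Z(2[1,1]+[2,2])$.

\end{document}
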